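\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.35in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
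\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\inte}{int}

\title[Topological $4$-manifolds and finitely many pieces]{Topological $4$-manifolds cannot be built from finitely many pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the category of $4$-dimensional topological cobordisms is not finitely generated over the smooth one: given finitely many compact topological $4$-manifolds, there is a compact contractible $4$-manifold which cannot be smoothed in the complement of any number of copies of them. We deduce that compact topological $4$-manifolds do not have atlases of uniformly bounded geometry, for any modulus of continuity, and that the Casson handles slicing knots must branch without bound at every depth. The proof combines stable smoothing with a relaxation of the anti-self-duality equation which at low energy cancels the effect of the stabilisations.
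\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about how much larger the category of topological cobordisms is than the smooth one in dimension $4$. In all other dimensions, Gomez Lopez and Kupers \cite{GLK} determined its classifying space by using smoothing theory to compare the two. They suggested that in dimension $4$ one should use stable smoothing theory, in which connected sums with $S^2\times S^2$ are permitted. Stably the difference between the two categories is generated by one manifold: every compact connected topological $4$-manifold becomes smoothable after adding at most one copy of a fixed non-smoothable manifold and some copies of $S^2\times S^2$. We show that before stabilisation no finite number of manifolds generates the difference.

Let $\cB$ be a collection of compact topological $4$-manifolds. We say that a compact topological $4$-manifold $W$ is \emph{$\cB$-smoothable} if there are finitely many disjoint submanifolds $B_1,\ldots,B_n\subset\inte(W)$, each homeomorphic to a member of $\cB$, such that $W\setminus\bigcup_i\inte(B_i)$ has a smooth structure. There is no bound on $n$, and no condition on the fundamental groups or boundaries of the members of $\cB$. Everything obtained by gluing together smooth manifolds and members of $\cB$, along all or part of their boundaries, is $\cB$-smoothable (Lemma \ref{lem.gluing}).

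By a theorem of Freedman, the Brieskorn sphere $\Sigma(2,3,6k-1)$ bounds a compact contractible topological $4$-manifold $\Delta_k$.

\begin{atheorem}\label{thm.main}
If $\cB$ is finite, then $\Delta_k$ is $\cB$-smoothable for only finitely many $k$.
\end{atheorem}

The reason is that an obstruction from smooth gauge theory survives the introduction of finitely many kinds of topological pieces. Fintushel and Stern \cite{FS} attach an integer $R(p,q,r)$ to the Brieskorn sphere $\Sigma(p,q,r)$, which we recall in Section \ref{sec.recollection}. For $\cB=\varnothing$ the following is their theorem.

\begin{atheorem}\label{thm.obstruction}
For every finite $\cB$ there is a number $N_\cB$ with the following property. If $R(p,q,r)=1$ and $pqr\geq N_\cB$, then $\Sigma(p,q,r)$ does not bound a $\cB$-smoothable oriented manifold $W$ with $H_1(W;\bZ/2)=0$ and positive definite intersection form.
\end{atheorem}

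Theorem \ref{thm.main} is a special case, as $R(2,3,6k-1)=1$.

Smooth manifolds have bounded geometry: by taking many small charts, one finds an atlas in which each chart meets a bounded number of others and the transition maps have a universal Lipschitz constant. One may ask for the same in the topological category, with an arbitrary modulus of continuity $\omega$ in place of the Lipschitz condition. We call this an $(m,\omega)$-atlas (Definition \ref{def.atlas}). Each compact manifold has one for some $(m,\omega)$, but no choice works for all of them.

\begin{atheorem}\label{thm.atlas}
For every $m$ and every modulus of continuity $\omega$, only finitely many of the manifolds $\Delta_k$ have an $(m,\omega)$-atlas.
\end{atheorem}

In Section \ref{sec.consequences} we also show that the homology cobordism group defined using $\cB$-smoothable manifolds has infinite rank, although the topological one is trivial, and we give the application to Casson handles.

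The proof of Theorem \ref{thm.obstruction} has three steps:
\begin{enumerate}[(1)]
\item We smooth each member of $\cB$ stably, once and for all. From $W$ this produces a smooth closed orbifold $X$. The number $b^+(X)$ is uncontrolled, but it is accounted for by spheres lying in disjoint copies of finitely many smooth manifolds.
\item For a connection $A$ which is almost flat on these copies, we use the spheres to define a space $\cV_A$ of self-dual forms of dimension $3b^+(X)$. We replace the equation $F_A^+=0$ by $F_A^+\in\cV_A$, which restores the expected dimension to what it would have been for a definite orbifold.
\item We prove that solutions of the new equation have energy at most $C/pqr$, where $C$ depends only on $\cB$. For large $pqr$ they therefore form a compact space, and counting the reducible ones gives a contradiction.
\end{enumerate}
The new ingredient is the estimate in (3). It holds because the spheres are topologically embedded and disjoint, so that their intersection form is positive with coefficients in \emph{every} flat bundle.

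\begin{remark}
The orbifold, the index computation and the final parity argument are due to Fintushel and Stern \cite{FS}. The idea of making the energy too small to affect a fixed part of the manifold is due to Furuta \cite{Fur}, and was developed in \cite{HK,NST}. When the members of $\cB$ are bounded by homology spheres one can cut them out, and Theorem \ref{thm.obstruction} then follows from Furuta's method. For general boundaries cutting out cannot work, see Example \ref{exam.twist}. Solving the anti-self-duality equation modulo a finite-dimensional space of forms, and defining such a space using small eigenvalues, goes back to Taubes \cite{Tau}.

The closest earlier limits on the regularity of Freedman's constructions that we know of are the theorem of Donaldson and Sullivan \cite{DS} that some $4$-manifolds have no quasiconformal structure, and the theorem of Kato \cite{Kat} that the Casson handles in the $K3$ surface are not of ``bounded type.''
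\end{remark}

\begin{remark}
Our examples have boundary, and we do not decide whether Theorems \ref{thm.main} and \ref{thm.atlas} have analogues for closed manifolds. Theorem \ref{thm.atlas} does not rule out H\"older atlases, because a H\"older condition is not preserved by rescaling. The constant $N_\cB$ comes from a compactness argument and is not effective.
\end{remark}

\subsection{Conventions}

\begin{convention}
Topological submanifolds are locally flat. The zero lattice counts as positive definite. A Brieskorn sphere is oriented as the link of a singularity, so that it bounds a simply-connected negative definite plumbing.
\end{convention}

\begin{convention}
We write $L^p_k$ for the Sobolev space with $k$ derivatives in $L^p$. A norm without subscript is an $L^2$-norm.
\end{convention}

\section{Recollection on instantons over Seifert orbifolds}\label{sec.recollection}
We recall the setting of \cite{FS}, with $\mathrm{U}(2)$-bundles in place of $\mathrm{SO}(3)$-bundles. General references for gauge theory are \cite{DK,Weh}, and the analytic results we need are stated in Appendix \ref{app.analysis}.

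\subsection{The orbifold}
Let $p,q,r\geq2$ be pairwise coprime. The homology sphere $\Sigma=\Sigma(p,q,r)$ has a circle action with three exceptional orbits, of orders $p$, $q$ and $r$. The mapping cylinder $Z=(\Sigma\times D^2)/S^1$ of the orbit map is a smooth orbifold with $\partial Z=\Sigma$ and three isolated singular points, whose isotropy groups are cyclic of orders $p$, $q$ and $r$. Orbifold line bundles on $Z$ are classified by $H^2_{S^1}(\Sigma;\bZ)$. By the Gysin sequence this group is infinite cyclic, generated by the class $e$ of the line bundle $L$ associated to the standard character. The rational self-intersection of this class is
\[e^2=-\frac{1}{pqr}.\]

Let $V$ be a compact connected oriented smooth $4$-manifold with $\partial V=-\Sigma$ and $b_1(V)=0$, and set $X\coloneqq Z\cup_\Sigma V$. As $\Sigma$ is a homology sphere, $b_1(X)=0$, $b^+(X)=b^+(V)$, and the group of orbifold line bundles on $X$ is the orthogonal sum
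\begin{equation}\label{eqn.picard}\bZ e\oplus H^2(V;\bZ).\end{equation}
We extend $L$ trivially over $V$.

\subsection{Connections}
Let $E\coloneqq L\oplus\bC$, and let $\fg$ be its bundle of trace-free skew-adjoint endomorphisms, metrised so that the bracket is the cross product. Let $\cA$ be the space of unitary $L^2_2$-connections on $E$ inducing a fixed smooth connection on $\det(E)$, or equivalently the space of orthogonal $L^2_2$-connections on $\fg$. We write $F_A$ for the $\fg$-valued curvature. For any orbifold metric on $X$, the Chern--Weil formula for $p_1(\fg)=e^2$ reads
\begin{equation}\label{eqn.chernweil}\|F_A^-\|^2-\|F_A^+\|^2=\frac{4\pi^2}{pqr}.\end{equation}

The group $\cG$ of unitary $L^2_3$-automorphisms of $E$ of determinant one acts on $\cA$. There are no flat connections on $\fg$ by \eqref{eqn.chernweil}, so the stabiliser of $A$ is either $\{\pm1\}$ or $\mathrm{U}(1)$. In the second case $A$ is called \emph{reducible}. It then preserves a splitting $E=L_1\oplus L_2$, unique up to order, and $\fg=\bR\oplus(L_1\otimes L_2^{-1})$. Its curvature is a closed real $2$-form representing $\pm2\pi x$, where $x=c_1(L_1)-c_1(L_2)$ satisfies $x^2=e^2$.

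\subsection{The index}
Let $0<\beta_p<p$ be given by $\beta_p\,qr\equiv-1\pmod p$, and define $\beta_q$ and $\beta_r$ similarly. By \cite{NZ}, the invariant of Fintushel and Stern is
\[R(p,q,r)=2\left(\frac{1}{pqr}+\frac{\beta_p}{p}+\frac{\beta_q}{q}+\frac{\beta_r}{r}\right)-3.\]

\begin{theorem}[Fintushel--Stern]\label{thm.index}
The operator $d_A^*\oplus d_A^+\colon\Omega^1(X;\fg)\to\Omega^0(X;\fg)\oplus\Omega^+(X;\fg)$ has index $R(p,q,r)-3b^+(X)$.
\end{theorem}

In \cite{FS} this is stated for definite $X$. The general case is the same computation, since in the orbifold index formula \cite{Kaw} the manifold $V$ enters only through the term $-3(1-b_1+b^+)$; see also \cite{HK}.

\begin{example}\label{exam.triples}
For $(2,3,6k-1)$ the numbers $\beta$ are $(1,2,5k-1)$, and $R=1$. If $pq+pr-qr=1$ they are $(1,q-1,r-1)$, and again $R=1$. The latter applies to $(2k+1,4k+1,4k+3)$.
\end{example}

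\section{Stable smoothing of the pieces}
In this section we replace the topological pieces by smooth ones, and record what is left of their origin. We begin with the closure property mentioned in the introduction.

\begin{lemma}\label{lem.gluing}
Every member of $\cB$ is $\cB$-smoothable. The result of gluing two $\cB$-smoothable manifolds by a homeomorphism between compact codimension zero submanifolds of their boundaries is $\cB$-smoothable.
\end{lemma}

\begin{proof}
Every $3$-manifold is smoothable, so a member of $\cB$ is the union of a copy of itself and a smooth collar. In a smooth $3$-manifold, every compact codimension zero submanifold is ambient isotopic to a smooth one, and every homeomorphism of compact smooth $3$-manifolds is isotopic to a diffeomorphism. Thus we can make the gluing smooth without changing the homeomorphism type of the result.
\end{proof}

\subsection{Marked pieces}

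\begin{definition}
A \emph{marked piece} is a compact connected oriented smooth $4$-manifold $P$ with finitely many disjoint \emph{topological} $2$-spheres $S_1,\ldots,S_k\subset\inte(P)$, $k\geq 1$, each of which has a neighbourhood homeomorphic to the oriented disc bundle of Euler number $+2$.
\end{definition}

\begin{proposition}\label{prop.smoothing}
For every finite $\cB$ there is a finite set $\cP$ of marked pieces with the following property. Let $W$ be a connected oriented $\cB$-smoothable manifold with $\partial W=\Sigma$ and positive definite intersection form. Then there is a smooth $V$ with $\partial V=-\Sigma$ and $H_1(V;\bZ)\cong H_1(W;\bZ)$, whose interior contains disjoint smooth oriented copies of members of $\cP$ having exactly $b^+(V)$ marked spheres in total.
\end{proposition}

\begin{proof}
We may assume that the members of $\cB$ are connected and oriented, and that each occurs with both orientations. For $B\in\cB$, let $B'=B$ if the Kirby--Siebenmann invariant of $B$ vanishes. Otherwise let $B'$ be the connected sum of $B$ with the closed simply-connected manifold with form $\langle-1\rangle$ and non-zero Kirby--Siebenmann invariant (Theorem \ref{thm.freedman}). By Theorem \ref{thm.stable}, there is a $k\geq1$ such that $P\coloneqq B'\#k(S^2\times S^2)$ is smoothable. Fix a smooth structure on $P$, and mark the diagonals of the $k$ summands $S^2\times S^2$. This defines $\cP$.

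Now replace each piece $B_i\subset-W$ by the corresponding $P$, gluing smoothly as in Lemma \ref{lem.gluing}. The resulting smooth manifold $V$ is homeomorphic to the connected sum of $-W$, some negative definite simply-connected manifolds, and one $S^2\times S^2$ for each marked sphere.
\end{proof}

\subsection{Forms dual to the marked spheres}\label{sec.forms}
For each $P\in\cP$ we fix the following data:
\begin{itemize}
\item a Riemannian metric,
\item a \emph{core} $P_0\subset\inte(P)$, which is the complement of an open smooth collar so thin that the marked spheres lie in $\inte(P_0)$,
\item for each $i$, a smooth immersion of $S^2$ homotopic to $S_i$ in $\inte(P_0)$, extended to an immersion $\varphi_i\colon N_i\to\inte(P_0)$ of its closed normal disc bundle,
\item a closed $2$-form $\tau_i$, compactly supported in $\inte(N_i)$, representing the Thom class.
\end{itemize}
We write $\varphi\colon N\to P_0$ and $\tau$ for the disjoint unions over $i$, and give $N$ the metric and orientation pulled back from $P$. The bundle $\fg$ is trivial over $V$, and we use the same letter for the trivial $\bR^3$-bundle over $P$. For a section $s$ of $\varphi^*\fg$, we define the $\fg$-valued $2$-form
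\[\eta(s)\coloneqq\varphi_*(\tau\otimes s)\]
by summing over the preimages of each point. It is supported in a fixed compact subset of $\inte(P_0)$, and the map $\eta$ is bounded on $L^p$ and on $L^2_1$.

The next lemma is the only place where we use that the marked spheres are disjoint and embedded.

\begin{lemma}\label{lem.flat}
Let $A$ be a smooth flat connection on $\fg$ over $P_0$, and let $s=(s_1,\ldots,s_k)$ be a parallel section of $\varphi^*\fg$. Then
\[\|\eta(s)^+\|^2-\|\eta(s)^-\|^2=2\sum_i|s_i|^2.\]
\end{lemma}

\begin{proof}
The left-hand side is $\int\langle\eta(s)\wedge\eta(s)\rangle$. The form $\eta(s)$ is $d_A$-closed, and is Poincar\'e dual to the cycle with local coefficients given by the immersed spheres and the sections $s_i$. So the integral is the self-intersection number of this cycle, which can be computed in the underlying topological manifold. Transporting $s_i$ along the homotopy from the $i$th immersed sphere to $S_i$ gives a homologous cycle $\sum_iS_i\otimes s_i'$, with $s_i'$ parallel and $|s_i'|=|s_i|$. The $S_i$ have disjoint simply-connected neighbourhoods, on which the local system is constant, and $S_i\cdot S_i=2$.
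\end{proof}

\begin{example}\label{exam.twist}
Positivity with constant coefficients would not be enough. The manifold $-\Sigma(2,3,6k-1)$ is $(+1)$-surgery on a twist knot, which has unknotting number one. The second homology of the trace of this surgery is thus generated by an immersed sphere of square $+1$ with one double point, and only finitely many manifolds occur as regular neighbourhoods of such spheres. Cutting them out, we see that every $\Sigma(2,3,6k-1)$ is cobordant to one of finitely many $3$-manifolds by a smooth cobordism whose intersection form vanishes. The double point is positive, so with holonomy $t\in\mathrm{U}(1)$ around the double point loop the self-intersection is $t-1+t^{-1}$, which changes sign.
\end{example}

\section{Almost flat connections on a piece}\label{sec.local}
In this section we extend Lemma \ref{lem.flat} to connections of small curvature. The constants depend only on $\cP$ and the data of Section \ref{sec.forms}, and all connections are of class $L^2_2$.

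\subsection{Almost parallel sections}
For a connection $A$ over $P_0$, let $\square_A$ be the Neumann Laplacian on sections of $\varphi^*\fg$, that is, the self-adjoint operator associated to the quadratic form $\|d_As\|^2$ on $L^2_1(N)$. Let $2\mu$ be the least positive eigenvalue of the Neumann Laplacian on functions on $N$.

\begin{definition}
We let $H_A\subset L^2_1(N;\varphi^*\fg)$ be the sum of the eigenspaces of $\square_A$ with eigenvalue less than $\mu$.
\end{definition}

The embedding $L^2_1\subset L^4$ shows that $\square_A\colon L^2_1\to(L^2_1)^*$ is a continuous polynomial function of $A\in L^4$. Integrating the resolvent around a contour, we see that the projection onto $H_A$ is a smooth function of $A\in L^4$, with values in bounded operators $L^2\to L^2_1$, wherever $\mu$ is not an eigenvalue.

\begin{proposition}\label{prop.local}
There are constants $\epsilon>0$, $0<\theta<1$ and $C_1$ with the following property. Let $P\in\cP$ have $k$ marked spheres, and let $A$ be a connection over $P_0$ with $\|F_A\|_{L^3(P_0)}<\epsilon$. Then $\mu$ is not an eigenvalue of $\square_A$, the space $H_A$ has dimension $3k$, and $s\mapsto\eta(s)^+$ is injective on $H_A$. Moreover, for $s\in H_A$ the form $\eta=\eta(s)$ satisfies
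\begin{enumerate}[\indent(a)]
\item $\|\eta^-\|\leq\theta\|\eta^+\|$,
\item $\|\eta^+\|_{L^3}\leq C_1\|\eta^+\|$,
\item $\left|\int\langle F_A\wedge\eta\rangle\right|\leq\frac{1-\theta}{4}\|F_A\|_{L^2(P_0)}\|\eta^+\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first consider a single $P$. Let $v$ be the largest of the volumes of the $N_i$. As $H^1(N;\bR)=0$, there is a $C_N$ such that $\|a\|_{L^2_1}\leq C_N\|da\|$ for all $1$-forms $a$ on $N$ with $d^*a=0$ and $*a|_{\partial N}=0$.

\medskip
\noindent\emph{Step 1: a compactness argument.} We claim that for small $\epsilon$ the following hold:
\begin{enumerate}[\indent(i)]
\item $\mu$ is not an eigenvalue of $\square_A$, and $H_A$ is the sum of one $3$-dimensional space for each $N_i$,
\item $\|\eta(s)^+\|^2-\|\eta(s)^-\|^2\geq v^{-1}\|s\|^2$ for $s\in H_A$,
\item in some $L^3_2$-trivialisation, $\varphi^*A=d+a$ with $\|a\|_{L^2_1}\leq2C_N\|\varphi^*F_A\|$.
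\end{enumerate}
These statements are gauge invariant. It suffices to show that every sequence $A_\nu$ with $\|F_{A_\nu}\|_{L^3}\to0$ has a subsequence for which they hold. By Theorem \ref{thm.uhlenbeck} (i), after passing to a subsequence and applying gauge transformations, $A_\nu$ converges weakly in $L^3_1$ and hence strongly in $L^6$. The limit $A_\infty$ is flat, so after a further gauge transformation it is smooth.

Each $N_i$ is simply-connected, so $\varphi^*A_\infty$ is trivial. Hence (i) holds for $A_\infty$, and $H_{A_\infty}$ consists of the parallel sections. By Lemma \ref{lem.flat}, (ii) holds for $A_\infty$ with $2v^{-1}$ in place of $v^{-1}$. By continuity in $L^4$, (i) and (ii) hold for $A_\nu$ with $\nu$ large.

Next apply Theorem \ref{thm.uhlenbeck} (ii) on $N$, with $\varphi^*A_\infty$ as the product connection. For large $\nu$ it gives trivialisations in which $\varphi^*A_\nu=d+a_\nu$ with $d^*a_\nu=0$, $*a_\nu|_{\partial N}=0$ and $\|a_\nu\|_{L^6}\to0$. Then
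\[\|a_\nu\|_{L^2_1}\leq C_N\|da_\nu\|\leq C_N\|\varphi^*F_{A_\nu}\|+C\|a_\nu\|_{L^4}\|a_\nu\|_{L^2_1},\]
and for large $\nu$ the last term is at most half of the left-hand side. This proves (iii).

\medskip
\noindent\emph{Step 2: proof of (a) and (b).} From (ii) we get $\|s\|^2\leq v\|\eta^+\|^2$, which gives injectivity. Choose $C_0>v^{-1/2}$ with $\|\eta(s)\|\leq C_0\|s\|$ for all sections $s$. Then (ii) gives (a) with $\theta^2=1-(vC_0^2)^{-1}$. For $s\in H_A$ we have $\|d_As\|^2\leq\mu\|s\|^2$, so the inequalities of Kato and Sobolev give
\begin{equation}\label{eqn.l4}\|s\|_{L^4}\leq C\|s\|.\end{equation}
This implies (b).

\medskip
\noindent\emph{Step 3: the periods of the curvature are quadratically small.} Work in the trivialisation of (iii), and write $F=\varphi^*F_A=da+\frac12[a\wedge a]$. Testing on constant sections, the min-max principle shows that the eigenvalues of $\square_A$ on $H_A$ are at most $C\|a\|^2$. Using \eqref{eqn.l4}, for $s\in H_A$ we obtain
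\[\|ds\|\leq\|d_As\|+C\|a\|_{L^4}\|s\|_{L^4}\leq C\|F\|\|s\|.\]
Write $s=\xi+s'$, where $\xi$ is given on each $N_i$ by the mean value of $s$. The Poincar\'e inequality gives $\|s'\|\leq C\|F\|\|s\|$. Since $\tau$ is closed and compactly supported, $\int_N\langle da,\xi\rangle\wedge\tau=0$. Therefore
\[\int_{P_0}\langle F_A\wedge\eta\rangle=\int_N\langle F,s\rangle\wedge\tau=\frac12\int_N\langle[a\wedge a],\xi\rangle\wedge\tau+\int_N\langle F,s'\rangle\wedge\tau.\]
In absolute value this is at most $C\|F\|^2\|s\|\leq C'\epsilon\|F_A\|_{L^2(P_0)}\|\eta^+\|$, where $C'$ does not change when $\epsilon$ is decreased.

Finally, take the largest $\theta$ and $C_1$ over the finite set $\cP$, and then take $\epsilon$ so small that the above applies and $C'\epsilon\leq(1-\theta)/4$ for all $P\in\cP$.
\end{proof}

By decreasing $\epsilon$ further, we also arrange that
\begin{equation}\label{eqn.period}\epsilon\,\|\varphi_{i*}\tau_i\|_{L^{3/2}}<2\pi\quad\text{for every marked sphere of every $P\in\cP$.}\end{equation}

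\subsection{An interior estimate}
The next lemma lets us pass from a bound on the energy back to the hypothesis of Proposition \ref{prop.local}.

\begin{lemma}\label{lem.interior}
There are constants $\epsilon'>0$ and $C_2$ such that every connection over $P\in\cP$ with $\|F_A\|_{L^2(P)}\leq\epsilon'$ satisfies
\[\|F_A\|_{L^3(P_0)}\leq C_2\left(\|F_A\|_{L^2(P)}+\|F_A^+\|_{L^3(P)}\right).\]
The same bound holds for the $L^3_1$-norm of $A$ in a Coulomb gauge on each of a fixed finite set of open balls covering $P_0$.
\end{lemma}

\begin{proof}
Cover $P_0$ by finitely many small balls whose doubles lie in $P$. On a doubled ball, Theorem \ref{thm.uhlenbeck} (iii) gives $A=d+a$ with $a\in L^3_1$, $d^*a=0$ and $\|a\|_{L^2_1}\leq C\|F_A\|_{L^2(P)}$. Let $\chi$ be a cut-off function equal to $1$ on the smaller ball. The elliptic estimate for $d^*\oplus d^+$ gives
\[\|\chi a\|_{L^3_1}\leq C\left(\|F_A^+\|_{L^3}+\|a\|_{L^4}\|\chi a\|_{L^{12}}+\|a\|_{L^3}\right).\]
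As $L^3_1\subset L^{12}$, the middle term can be absorbed when $\epsilon'$ is small. On the smaller ball this bounds $\|a\|_{L^3_1}$, and also $\|[a\wedge a]\|_{L^3}\leq C\|a\|_{L^4}\|a\|_{L^{12}}$.
\end{proof}

\section{The relaxed moduli space}
In this section we prove Theorem \ref{thm.obstruction}. Suppose that $R(p,q,r)=1$ and that $W$ is as in its statement; we may assume that $W$ is connected. Let $V$ be given by Proposition \ref{prop.smoothing}, and let $X=Z\cup V$. By a \emph{piece} we now mean one of the disjoint copies in $V$ of a member of $\cP$. Choose any orbifold metric on $X$ which restricts to the fixed metric on every piece.

\subsection{The equation}
Let $\cU\subset\cA$ be the $\cG$-invariant open set of connections with $\|F_A\|_{L^3(P_0)}<\epsilon$ for every piece $P$. For $A\in\cU$ we set
\[\cV_A\coloneqq\bigoplus_{\text{pieces }P}\{\eta(s)^+\mid s\in H_{A|P_0}\}\subset L^2_1(X;\Lambda^+\otimes\fg).\]
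By Proposition \ref{prop.local} these spaces form a smooth $\cG$-equivariant vector bundle over $\cU$ of rank $3b^+(X)$. Let $\Pi_A$ be the $L^2$-orthogonal projection of $L^2_1(X;\Lambda^+\otimes\fg)$ onto the orthogonal complement $\cV_A^\perp$.

\begin{definition}
The \emph{relaxed moduli space} $\cM\subset\cU/\cG$ is the zero set of the equivariant section $\Phi(A)\coloneqq\Pi_AF_A^+$ of $\cV^\perp$. That is, it consists of the classes of those $A\in\cU$ with $F_A^+\in\cV_A$.
\end{definition}

\begin{lemma}\label{lem.fredholm}
At a zero $A$, the derivative $D\colon\ker(d_A^*)\to\cV_A^\perp$ of $\Phi$ along the slice is Fredholm. It has index $1$ if $A$ is irreducible and index $2$ if $A$ is reducible.
\end{lemma}

\begin{proof}
We have $D(a)=\Pi_Ad_A^+a+(\partial_a\Pi)F_A^+$. The second term is a bounded function of $a\in L^4$, so it is a compact operator on $L^2_2$. Composing with $\Pi_A$ raises the index by $3b^+(X)$. By Theorem \ref{thm.index}, the index of $D$ is thus $R(p,q,r)$ plus the dimension of the stabiliser of $A$.
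\end{proof}

\subsection{The energy estimate}
Call $A\in\cA$ \emph{balanced} if $F_A^+$ vanishes outside the cores, and on each core $F_A^+=\eta^+$ for some $\fg$-valued $2$-form $\eta$ satisfying (a), (b) and (c) of Proposition \ref{prop.local}. The zeroes of $\Phi$ are balanced. We do not assume that a balanced connection lies in $\cU$; this will be a consequence.

\begin{proposition}\label{prop.energy}
There are constants $C_3$ and $N_\cB$, independent of $W$ and $(p,q,r)$, such that every balanced connection $A$ has the following properties:
\begin{enumerate}[\indent(i)]
\item the integral of $|F_A|^2$ over the complement of the cores is at most $4\pi^2/pqr$,
\item $\|F_A\|^2_{L^2(X)}\leq C_3/pqr$,
\item if $pqr\geq N_\cB$, then $\|F_A\|_{L^2(X)}\leq\epsilon'$, and $\|F_A\|_{L^3(P_0)}\leq\epsilon/2$ for every piece $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Taking integrals and norms over one core, we have
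\[\int\langle F_A\wedge\eta\rangle=\langle F_A^+,\eta^+\rangle_{L^2}-\langle F_A^-,\eta^-\rangle_{L^2}.\]
Since $\eta^+=F_A^+$, inequalities (a) and (c) give
\[\|F_A^+\|\leq\theta\|F_A^-\|+\frac{1-\theta}{4}\left(\|F_A^+\|+\|F_A^-\|\right).\]
Rearranging,
\begin{equation}\label{eqn.balance}\|F_A^+\|_{L^2(P_0)}\leq\lambda\|F_A^-\|_{L^2(P_0)}\qquad\text{with }\lambda\coloneqq\frac{1+3\theta}{3+\theta}<1.\end{equation}
Each core thus makes a non-negative contribution to the left-hand side of \eqref{eqn.chernweil}, and this proves (i).

The cores are disjoint and $F_A^+$ vanishes outside them. Squaring \eqref{eqn.balance} and summing over the cores therefore gives $\|F_A^+\|_{L^2(X)}\leq\lambda\|F_A^-\|_{L^2(X)}$, however many there are. Together with \eqref{eqn.chernweil} this proves (ii), with $C_3=4\pi^2(1+\lambda^2)/(1-\lambda^2)$.

Finally, if $C_3/pqr\leq(\epsilon')^2$, then Lemma \ref{lem.interior} and (b) give
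\[\|F_A\|_{L^3(P_0)}\leq C_2(1+C_1)\sqrt{C_3/pqr}.\]
We choose $N_\cB$ accordingly.
\end{proof}

From now on we assume that $pqr\geq N_\cB$.

\begin{proposition}\label{prop.compact}
The space $\cM$ is compact.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $X$. We first show that all covariant derivatives of $F_A$ are uniformly bounded for $[A]\in\cM$.

Near a point outside the cores, $A$ is anti-self-dual. By Proposition \ref{prop.energy} (i), its energy on a uniformising ball is at most $4\pi^2\max(p,q,r)/pqr<16\pi^2$. So Theorem \ref{thm.uhlenbeck} (iv) applies.

Near a point of a core, Lemma \ref{lem.interior} gives $A=d+a$ with $d^*a=0$ and $a$ bounded in $L^3_1$. Write $F_A^+=\sum_jc_j\eta(s_j)^+$, where the $s_j$ are an orthonormal basis of $H_A$ consisting of eigensections. The coefficients $c_j$ are bounded by Step 2 of the proof of Proposition \ref{prop.local}, and the $s_j$ are bounded in $L^2_1$ in this gauge. Shrink the ball so that each component of its preimage which meets the support of $\tau$ maps isometrically onto it. The restrictions $u_l$ of the $s_j$ to these components are then sections over the ball, and we have a system
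\[d^*a=0,\qquad d^+a=-\tfrac12[a\wedge a]^++\sum_l\sigma_l\otimes u_l,\qquad d_A^*d_Au_l=\mu_lu_l.\]
Here $0\leq\mu_l<\mu$, and the $\sigma_l$ are bounded multiples of fixed smooth self-dual forms. This is a semilinear elliptic system. Since $a$ is bounded in $L^{12}$, two applications of the interior estimate to the last equation bound $u_l$ in $L^3_1$ and then in $L^6_1$. The first two equations then bound $a$ in $L^6_1$. The spaces $L^6_k$ for $k\geq1$ are closed under multiplication, so by induction we bound all derivatives on a smaller ball.

By Theorem \ref{thm.uhlenbeck} (v), every sequence in $\cM$ now has a subsequence which converges in $\cA/\cG$. The limit lies in $\cU/\cG$ by Proposition \ref{prop.energy} (iii), and so it is a zero of $\Phi$.
\end{proof}

\subsection{Reducible solutions}
Let $T$ be the space of real $2$-forms on $X$ spanned by the forms $\varphi_{i*}\tau_i$ of all the pieces. These are closed and dual to the marked spheres. Hence $T$ maps isomorphically to a maximal positive definite subspace of $H^2(X;\bR)$. Write $T^+=\{\eta^+\mid\eta\in T\}$. The harmonic part of $\eta^+$ is the self-dual part of the harmonic representative of $[\eta]$, which is non-zero if $[\eta]^2>0$. Thus $T^+$ is a complement to the image of $d^+$. As $b_1(X)=0$, we conclude that
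\begin{equation}\label{eqn.abelian}d^+\colon\ker(d^*)\longrightarrow L^2_1(X;\Lambda^+)/T^+\end{equation}
is an isomorphism, where $\ker(d^*)$ consists of real $1$-forms of class $L^2_2$.

If $A\in\cU$ is reducible, then on the summand $\bR\subset\fg$ the operator $\square_A$ is the Laplacian on functions. The part of $H_A$ fixed by the stabiliser therefore consists of the locally constant functions. So the fixed part of $\cV_A$ is $T^+$, and $\Phi(A)=0$ if and only if $F_A^+\in T^+$.

\begin{proposition}\label{prop.reducible}
The number of reducible points of $\cM$ is $|H_1(W;\bZ)|$, which is odd.
\end{proposition}

\begin{proof}
Let $A$ be a reducible zero, preserving $E=L_1\oplus L_2$. By \eqref{eqn.picard}, the class $x=2c_1(L_1)-e$ has the form $me+2y$ with $m$ odd and $y\in H^2(V;\bZ)$. By \eqref{eqn.period} and H\"older's inequality, the integer obtained by evaluating $x$ on a marked sphere is zero. So $y$ is orthogonal to a maximal positive definite subspace, and $y^2\leq0$ with equality only if $y$ is torsion. The equation $x^2=e^2$ reads
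\[-\frac{m^2}{pqr}+4y^2=-\frac{1}{pqr},\]
and forces $m=\pm1$ and $y$ to be torsion. We order the summands so that $m=1$. Then $L_1=L\otimes L_y$ and $L_2=L_y^{-1}$, where $c_1(L_y)=y$, and $y$ depends only on $[A]$.

Conversely, let $y$ be torsion. The bundle $L_y$ is trivial over $Z$, and the $\mathrm{SU}(2)$-bundle $L_y\oplus L_y^{-1}$ over $(V,\partial V)$ has relative second Chern class $-y^2=0$. So there is an isomorphism $(L\otimes L_y)\oplus L_y^{-1}\cong E$ compatible with determinants. Since \eqref{eqn.abelian} is an isomorphism, up to gauge there is exactly one connection $A$ which preserves this splitting and has $F_A^+\in T^+$.

It remains to see that this $A$ lies in $\cU$. On each core, $F_A^+=\eta^+$ for a real linear combination $\eta$ of the $\varphi_{i*}\tau_i$. Inequalities (a) and (b) hold for $\eta$ by Proposition \ref{prop.local} applied to the product connection. Inequality (c) holds because $\int F_A\wedge\eta=0$, as $x$ vanishes on the marked spheres. Thus $A$ is balanced, and $A\in\cU$ by Proposition \ref{prop.energy} (iii).

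Finally, $H_1(V;\bZ)\cong H_1(W;\bZ)$ is finite of odd order, and is isomorphic to the torsion subgroup of $H^2(V;\bZ)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm.obstruction}}

\begin{proof}[Proof of Theorem \ref{thm.obstruction}]
We will perturb $\cM$ to a compact $1$-manifold whose boundary is the set of reducible points. This contradicts Proposition \ref{prop.reducible}.

First we note that small perturbations preserve compactness. Given finitely many smooth equivariant sections $\sigma_j$ of $\cV^\perp$, the map $(A,t)\mapsto\Phi(A)+\sum_jt_j\sigma_j(A)$ is Fredholm along slices at the points of $\cM\times\{0\}$, and hence proper near them. By Proposition \ref{prop.compact}, there are an open neighbourhood $\cN$ of $\cM$ and a $t_0>0$ such that its zeroes in $\overline{\cN}\times\{|t|\leq t_0\}$ form a compact set. None of them lie on the frontier of $\cN$ when $t=0$, so none do when $t$ is small. For such $t$, the zeroes in $\cN$ form a compact set.

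\medskip
\noindent\emph{Step 1: the reducible points.} At a reducible zero, the derivative $D$ is equivariant for the stabiliser $\mathrm{U}(1)$. It is therefore the sum of its restriction to the fixed subspaces and a complex-linear operator $D_\bC$. The former is the isomorphism \eqref{eqn.abelian}, so $D_\bC$ has complex index $1$ by Lemma \ref{lem.fredholm}. Choose a complex-linear map $\ell$ from $\ker(D_\bC)$ onto a complement of the image of $D_\bC$, and precompose it with the orthogonal projection of the slice onto $\ker(D_\bC)$. Using an equivariant local trivialisation of $\cV^\perp$ and an invariant cut-off function, $\ell$ gives an equivariant section, which vanishes at all reducible connections.

Add a small non-zero multiple of such a section for each reducible zero, and restrict to a neighbourhood $\cN$ as above. The zero set is still compact and has the same reducible points, and the derivative at each of these is now surjective. Near such a point, the zero set in the slice is an invariant smooth surface on whose tangent plane $\mathrm{U}(1)/\{\pm1\}$ acts by rotation. Its quotient is a half-open interval.

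\medskip
\noindent\emph{Step 2: the irreducible points.} The zeroes at which the derivative is not surjective now form a compact set of irreducible points. Choose finitely many equivariant sections, supported among the irreducible connections, which span the cokernel at each of them. The resulting family of sections is transverse to zero along its zero set for $t=0$, and hence for small $t$. By Sard's theorem there is a small $t$ for which the perturbed section is itself transverse to zero. Its zero set is the required compact $1$-manifold.
\end{proof}

\section{Consequences}\label{sec.consequences}

\subsection{Atlases of bounded geometry}
Let $D_t\subset\bR^4$ be the closed ball of radius $t$ around the origin. A \emph{modulus of continuity} is a continuous increasing function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. For a compact $4$-manifold $W$, let $\widehat W$ be obtained by attaching an open external collar.

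\begin{definition}\label{def.atlas}
Let $m$ be a positive integer. An \emph{$(m,\omega)$-atlas} for $W$ is a finite family of open embeddings $h_i\colon\bR^4\to\widehat W$ such that
\begin{enumerate}[\indent(i)]
\item the sets $h_i(D_1)$ cover $W$, and each $h_i^{-1}(W)$ is either $\bR^4$ or $\{x_1\geq0\}$,
\item each $h_i(D_4)$ meets at most $m$ of the other $h_j(D_4)$,
\item if $x,y\in D_4$ and $h_i(x)=h_j(y)$, then $h_j^{-1}h_i$ is defined on the closed ball of radius $1/m$ around $x$ and has modulus of continuity $\omega$ there.
\end{enumerate}
\end{definition}

The number of charts is not bounded. Theorem \ref{thm.atlas} follows from Theorem \ref{thm.main} and the next proposition.

\begin{proposition}
For every $(m,\omega)$ there is a finite $\cB$ such that every compact $4$-manifold with an $(m,\omega)$-atlas is $\cB$-smoothable.
\end{proposition}

\begin{proof}
By \emph{uniform} we mean depending only on $(m,\omega)$. Spaces of embeddings have the compact-open topology. By (iii), applied to a transition map and its inverse, and the Arzel\`a--Ascoli theorem, the restrictions of the transition maps to balls of a uniform small radius lie in a uniform compact set of embeddings.

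By (ii) we can colour the charts with colours $1,\ldots,m+1$ so that the sets $h_i(D_4)$ of each colour are disjoint. Starting from $U_0\coloneqq\widehat W\setminus\inte(W)$, we shall construct
\[U_c\coloneqq U_{c-1}\cup\bigcup_{\text{$i$ of colour $c$}}h_i(Q_i),\]
where $Q_i$ is a topological ball with $D_1\subset Q_i\subset\inte(D_2)$. Then $U_{m+1}=\widehat W$. For $t\in[-\infty,\infty]$ let $\mathbb H_t=\{x_1\leq t\}\subset\bR^4$. We maintain the following hypothesis, which holds for $c=0$ by (i):
\begin{itemize}
\item[$(*_c)$] There is a uniform compact set $\cK_c$ of embeddings $\bR^4\to\bR^4$ such that for each $i$ and $x\in D_3$ there are $f\in\cK_c$ and $t\in[-\infty,\infty]$ with $f(0)=x$ and $(h_if)^{-1}(U_c)=\mathbb H_t$.
\end{itemize}
We call $(f,t)$ a \emph{flattening} at $x$. The images of flattenings can be made uniformly small, by precomposing in each coordinate with a fixed increasing homeomorphism of $\bR$ onto a short interval that fixes $0$.

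\medskip
\noindent\emph{Step 1: a compact space of local pictures.} Assume $(*_{c-1})$. There is a uniform $\rho>0$ such that the image of each $f\in\cK_{c-1}$ contains the ball of radius $\rho$ around $f(0)$. Fix points $x_1,\ldots,x_n\in D_3$ such that the union $\Omega$ of the open $\rho$-balls around them contains $D_3$. To each chart of each atlas assign flattenings $(f_l,t_l)$ at these points, and let $\Xi$ be the closure in $(\cK_{c-1}\times[-\infty,\infty])^n$ of the set of all resulting tuples. It is compact.

The sets $f_l(\mathbb H_{t_l})$ agree on the overlaps of the images of the $f_l$, and by invariance of domain this property passes to limits. So each $z\in\Xi$ determines a closed codimension zero submanifold $Y_z\subset\Omega$. The maps $f_l$ provide product charts for this family over $\Xi$. By Theorem \ref{thm.union}, each $z_0\in\Xi$ has a closed neighbourhood $\Xi_0$ over which there is a continuous family of embeddings $g_z\colon O\to\Omega$, with $O$ an open neighbourhood of $D_3$, such that $g_{z_0}$ is the inclusion and $g_z^{-1}(Y_z)=O\cap Y_{z_0}$.

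\medskip
\noindent\emph{Step 2: choosing the balls.} Using Theorem \ref{thm.transversality}, move $D_{3/2}$ by a small ambient isotopy to a ball $Q$ whose boundary is transverse to $\partial Y_{z_0}$. Shrink $\Xi_0$ so that $D_1\subset g_z(Q)\subset D_{7/4}$ and $D_2\subset g_z(D_{5/2})$ for all $z\in\Xi_0$. Fix a finite cover of $\Xi$ by such sets $\Xi_0$. For a chart $h_i$ of colour $c$ with tuple $z$, choose a member of this cover containing $z$ and set $Q_i\coloneqq g_z(Q)$.

The closure of $h_i(Q_i)\setminus U_{c-1}$ is homeomorphic to the closure of $Q\setminus Y_{z_0}$. It is thus a compact $4$-manifold from a uniform finite list, and it is attached to $U_{c-1}$ along a compact codimension zero submanifold of its boundary.

\medskip
\noindent\emph{Step 3: verifying $(*_c)$.} Let $h_j$ be a chart and $x\in D_3$. Suppose first that $h_j(x)=h_i(y)$ with $i$ of colour $c$ and $y\in D_2$. On a uniform neighbourhood of $y$, the set $h_i^{-1}(U_c)$ agrees with $g_z(Q\cup(O\cap Y_{z_0}))$. The fixed submanifold $Q\cup Y_{z_0}$ has a compact set of flattenings at the points of $D_{5/2}$. Making their images small and composing with $g_z$ and $h_j^{-1}h_i$, we obtain flattenings at $x$ from a uniform compact set.

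Otherwise, (iii) and the inclusions $Q_i\subset D_{7/4}$ show that $h_j$ maps a uniform ball around $x$ into the complement of the $h_i(Q_i)$ of colour $c$. We can then use a flattening from $(*_{c-1})$, with its image made small.

\medskip
Let $\cB$ be the union of the $m+1$ finite lists. We have obtained $W$, with a closed external collar attached, from $\partial W\times[0,1]$ by successively gluing on members of $\cB$. Now apply Lemma \ref{lem.gluing}.
\end{proof}

\subsection{Homology cobordism}
Let $\Theta^\cB$ be the quotient of the smooth homology cobordism group of homology $3$-spheres by the subgroup of those bounding a $\cB$-smoothable homology ball. For $\cB=\varnothing$ the following is the main theorem of \cite{Fur}, while $\Theta^\cB=0$ if $\cB$ contains all compact $4$-manifolds.

\begin{corollary}
If $\cB$ is finite, then $\Theta^\cB$ contains a free abelian group of infinite rank.
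\end{corollary}

\begin{proof}
Choose $\Sigma_j=\Sigma(2,3,6k_j-1)$ inductively, with $k_j$ so large that Theorem \ref{thm.obstruction} applies to $\Sigma_j$ and $\cB_j\coloneqq\cB\cup\{\Delta_{k_1},\ldots,\Delta_{k_{j-1}}\}$. Suppose that $m_1\Sigma_1+\cdots+m_j\Sigma_j=0$ with $m_j>0$. Attaching $3$-handles to a homology ball which realises this relation, we get a $\cB$-smoothable manifold with the homology of a punctured $4$-sphere, bounded by the corresponding disjoint union. Cap off the copies of $\pm\Sigma_i$ for $i<j$ with copies of $\Delta_{k_i}$. Cap off all but one of the copies of $\Sigma_j$ with the negative definite plumbing, with its orientation reversed. The result is a positive definite $\cB_j$-smoothable manifold with $H_1=0$ and boundary $\Sigma_j$, which is impossible.
\end{proof}

\subsection{Casson handles}
The pretzel knots $K_k\coloneqq P(-2k-1,4k+1,4k+3)$, studied by Endo \cite{End}, have Alexander polynomial one. They are therefore topologically slice \cite[Section 11.7]{FQ}, and so they are attaching circles of Casson handles smoothly embedded in the $4$-ball \cite{Gom}. However complicated one allows the first stages of such a handle to be, it can never become simple afterwards.

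\begin{corollary}
For every $m$, the following holds for all sufficiently large $k$. In a Casson handle smoothly embedded in the $4$-ball with attaching circle $K_k$, any six consecutive stages contain a kinky handle with more than $m$ double points.
\end{corollary}

\begin{proof}
There are finitely many six-stage Casson towers $G$ with at most $m$ double points in each kinky handle. In each of them, fix a topological $2$-handle $H$ with the same framed attaching circle (Theorem \ref{thm.freedman}). Let $\cB$ consist of the closures of the complements $G\setminus H$ and all their double covers. This is a finite collection.

Suppose that stages $j+1,\ldots,j+6$ violate the conclusion. They form disjoint towers $G_1,\ldots,G_n$ from our list, attached to the union $G_0$ of the first $j$ stages. (If $j=0$, let $G_0$ be a collar of the attaching region.) Delete the interiors of the $G_i$ for $i\geq1$ from the $4$-ball and add the handles $H_i$. The resulting submanifold $W_0$ is obtained from a smooth manifold by attaching $2$-handles along smooth framed circles, which gives it a smooth structure. In this structure $G_0\cup\bigcup_iH_i$ is a standard $2$-handle, so $K_k$ bounds a smooth disc in $W_0$.

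The double cover of the $4$-ball branched over this disc is a $\bZ/2$-homology ball. It is $\cB$-smoothable, because the part lying over $W_0$ is smooth. With a suitable orientation its boundary is $\Sigma(2k+1,4k+1,4k+3)$. By Example \ref{exam.triples}, this contradicts Theorem \ref{thm.obstruction} for large $k$.
\end{proof}

\appendix

\section{Foundational results}
We state here the results from the literature on which the proofs rest.

\subsection{Topological $4$-manifolds}

\begin{theorem}[{\cite{Fre}, \cite[Sections 9.3 and 10.1]{FQ}, \cite{GS}}]\label{thm.freedman}
Every homology $3$-sphere bounds a compact contractible topological $4$-manifold. There is a closed simply-connected $4$-manifold with form $\langle-1\rangle$ and non-zero Kirby--Siebenmann invariant. A six-stage Casson tower contains a topological $2$-handle with the same framed attaching circle.
\end{theorem}

The Kirby--Siebenmann invariant of a compact connected $4$-manifold $B$ lies in $H^4(B,\partial B;\bZ/2)\cong\bZ/2$, and is additive under connected sum.

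\begin{theorem}[{Stable smoothing, \cite[Section 8.6]{FQ}}]\label{thm.stable}
If this invariant vanishes, then $B\#k(S^2\times S^2)$ is smoothable for all sufficiently large $k$.
\end{theorem}

\begin{theorem}[{Transversality, \cite[Section 9.5]{FQ}}]\label{thm.transversality}
Let $Y$ be a bicollared hypersurface in a $4$-manifold, closed as a subset, and let $Y'$ be a compact hypersurface without boundary. After an arbitrarily small ambient isotopy of $Y'$, each point of $Y\cap Y'$ has a chart in which $Y$ and $Y'$ are distinct coordinate hyperplanes.
\end{theorem}

The following is a case of Siebenmann's union lemma \cite[Theorem 6.9 and Complement 6.10]{Sie}; see also \cite[Appendix A]{GLK}.

\begin{theorem}[Union lemma]\label{thm.union}
Let $\Omega$ be a manifold and let $\mathcal Y\subset\Xi\times\Omega$ be closed. Suppose that near each point the pair $(\Xi\times\Omega,\mathcal Y)$ is a product over $\Xi$, whose fibre is a manifold with a codimension zero submanifold. Then each compact subset of a fibre $\{z_0\}\times\Omega$ lies in a single such product chart, which is the inclusion over $z_0$.
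\end{theorem}

\subsection{Connections}\label{app.analysis}
Parts (i)--(iii) of the next theorem are \cite[Theorems A, 8.1 and B]{Weh}, and go back to \cite{Uhl}. Parts (iv) and (v) are contained in the proof of the compactness theorem in \cite[Section 4.4]{DK}. The number $16\pi^2$ is the least energy of a non-trivial instanton on $S^4$ in our normalisation. At an orbifold point in (v) one uses a radial gauge, which is equivariant.

\begin{theorem}[Uhlenbeck]\label{thm.uhlenbeck}
The following hold for $\mathrm{SO}(3)$-connections in dimension $4$.
\begin{enumerate}[\indent(i)]
\item On a compact manifold, possibly with boundary, a sequence of $L^3_1$-connections with curvature bounded in $L^3$ has a subsequence which converges weakly in $L^3_1$ after $L^3_2$-gauge transformations.
\item On such a manifold, for each $c$ there are $\delta$ and $C$ such that if $\|a\|_{L^3_1}\leq c$ and $\|a\|_{L^6}\leq\delta$, then $d+a$ is $L^3_2$-gauge equivalent to $d+a'$, where $d^*a'=0$, $*a'$ vanishes on the boundary, and $\|a'\|_{L^6}\leq C\|a\|_{L^6}$.
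\item On a small geodesic ball, an $L^3_1$-connection with $\|F_A\|$ sufficiently small is gauge equivalent to $d+a$, where $a\in L^3_1$, $d^*a=0$ and $\|a\|_{L^2_1}\leq C\|F_A\|$.
\item For anti-self-dual connections on a ball with $\|F_A\|^2\leq c<16\pi^2$, each covariant derivative of the curvature is uniformly bounded on compact subsets of the interior.
\item On a fixed bundle over a closed orbifold with isolated singular points, a sequence of connections for which each covariant derivative of the curvature is uniformly bounded has a subsequence which converges smoothly after gauge transformations. For the bundle $\fg$ these can be taken in $\cG$.
\end{enumerate}
\end{theorem}

\end{document}
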